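\documentclass{amsart}
\usepackage{amssymb,amsthm,enumerate,hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{hypothesis}[equation]{Hypothesis}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{chunk}[equation]{}

\newcommand{\mco}{\mathcal{O}}
\newcommand{\mcn}{\mathcal{N}}
\newcommand{\mcl}{\mathcal{L}}
\newcommand{\mci}{\mathcal{I}}
\newcommand{\mcu}{\mathcal{U}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}_p}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\tm}{\widetilde{\mathfrak{m}}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\rbar}{\overline{r}}
\newcommand{\sbar}{\overline{\sigma}}
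\newcommand{\eps}{\varepsilon}
\newcommand{\ebar}{\overline{\varepsilon}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\wot}{\mathbin{\widehat{\otimes}}}
\newcommand{\pos}[1]{[\![{#1}]\!]}
\DeclareMathOperator{\hh}{H}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[Level lowering for torsion classes]{Level lowering and base change for torsion classes over CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a CM field of degree divisible by four that contains an imaginary quadratic field. We prove that a Fontaine--Laffaille mod $p$ Galois representation with large image that occurs in the middle cohomology of an arithmetic manifold for $\GL_n$ over $F$ also occurs at the level given by its Artin conductor. We also prove that occurrence ascends and descends along solvable CM extensions unramified at $p$. The classes may be torsion, and no conjecture is assumed. The main step is a depth argument that forces the boundary of the $\mathrm U(n,n)$ Shimura variety to carry cohomology.
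\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is about the levels, and the base fields, at which a mod $p$ Galois representation $\rhobar$ appears in the cohomology of arithmetic manifolds. For modular curves, Ribet~\cite{Ribet} showed how to remove from the level the primes at which $\rhobar$ is unramified. For Hilbert modular forms and unitary groups, the optimal level is reached by the method of Khare and Wintenberger~\cite{KW}, as developed in \cite{Gee,BLGGT}. In these cases a non-Eisenstein eigenclass lifts to characteristic zero, so solvable base change for it comes from the trace formula.

For $\GL_n$ over a field with a complex place an eigenclass need not lift, and these arguments are unavailable. Iyengar, Khare and Manning~\cite{IKM1,IKM2} prove, granting conjectures in the style of \cite{CG}, integral $R=\mathbb T$ theorems and freeness of Hecke modules for $\mathrm{PGL}_2$ at non-minimal levels. They work upwards from an eigenclass at the minimal level. Its existence has to be assumed, even when there is a cusp form at a higher level. Taylor's Ihara avoidance, as used in \cite{Ten}, gets around level lowering by enlarging the field, but it produces no class of lower level over the original one. Functoriality for torsion classes was put forward by Calegari and Venkatesh~\cite{CV}. The closest result on base change that I know is that of Treumann and Venkatesh~\cite{TV}, which is confined to cyclic extensions of degree $p$.

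Here we prove level lowering, solvable base change and solvable descent for $\GL_n$, for every $n\ge2$, over a large class of CM fields $F$. Call $\rhobar$ modular if it occurs in the middle integral cohomology. This holds for the reduction of any cusp form of weight zero, and it is expected to hold for every non-Eisenstein torsion eigenclass. The main result is Theorem~\ref{th:main}. Under Hypothesis~\ref{hy:main}, it says that \emph{if $\rhobar$ is modular of some level prime to $p$ over one solvable CM extension of $F$ unramified at $p$, then over every such extension, including $F$, it is modular of level equal to its Artin conductor.} We use neither the conjectures of \cite{CG,IKM1} nor a characteristic zero lift of $\rhobar$.

The proof goes through $\mathrm U(n,n)$, in whose boundary the manifolds for $\GL_n$ lie. For a twist $\sbar$ of $\rhobar$, put $\rbar=\sbar\oplus\sbar^{c,\vee}\ebar^{1-2n}$. The passage from a boundary class to a cusp form congruent to $\rbar$ is the basis of \cite{HLTT,Scholze,Ten}. Theorem~\ref{th:criterion} is a converse: for a suitable twist, such a cusp form forces a boundary class to exist. If there were none, the patched cohomology of the Shimura variety would be maximal Cohen--Macaulay. The Galois action splits it into too many consecutive graded pieces for this to be possible. The converse lets us change the level and the field on the unitary side, where the forms have characteristic zero.

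Both steps need patching at the reducible representation $\rbar$. This has been approached through connectedness arguments by Skinner and Wiles~\cite{SW}, by Allen, Newton and Thorne~\cite{ANT}, and recently by Dotto and Thorne~\cite{DT}. The results of \cite{ANT} require a Steinberg place, which we cannot afford. We instead choose Taylor--Wiles primes that make the quadratic relations in the deformation ring generic; see Proposition~\ref{pr:TW}. The description of such rings by generalized matrix algebras and cup products is due to Bella\"iche and Chenevier~\cite{BC} and to Wang-Erickson~\cite{WE}. Choosing primes to control cup products recalls the work of Labute~\cite{Labute}.

Imaginary quadratic base fields are not covered, and we do not treat the weight part of Serre's conjecture; see \ref{ch:limits}.

\section{Generic relations and depth}
\label{se:algebra}

Throughout, $\mco$ is the ring of integers in a finite extension of $\QQ_p$, enlarged when necessary, with uniformizer $\varpi$ and residue field $k$.

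\begin{chunk}
\label{ch:Z}
Fix integers $m\ge2$ and $b_+,b_-\ge m$. Let $x$ and $y$ be columns of indeterminates of lengths $b_+$ and $b_-$. Let $T^\pm$ be matrices of indeterminates of sizes $(b_\pm-m)\times b_\pm$, and let $e$ be the total number of their entries. Grade the ring
\[
\mco[T^+,T^-,x,y]/(T^+x,\,T^-y)
\]
by $\deg x_i=1$, $\deg y_j=-1$ and $\deg T^\pm_{ij}=0$. Let $Z_0$ be its part of degree zero, and let $Z$ be the completion of $Z_0$ at $(\varpi,T^\pm_{ij},x_iy_j)$.
\end{chunk}

\begin{lemma}
\label{le:Z}
Let $B$ be a complete noetherian local $\mco$-algebra with residue field $k$. If $B$ is a domain, then $B\wot Z$ is a domain of dimension $\dim B+e+2m-1$.
\end{lemma}

\begin{proof}
Consider the scheme $T^+x=0$ over any field. The part where $x\ne0$ is a vector bundle over a punctured affine space, and its codimension $b_+-m$ equals the number of equations. The part where $x=0$ has larger codimension, so it contains no component. The scheme is thus an irreducible, generically reduced complete intersection, and hence is integral. The same holds for $T^-y=0$.

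So the graded ring is $\mco$-flat with geometrically integral fibres of dimension $e+2m$. Then $Z_0$ has the same properties, with fibres of dimension $e+2m-1$. Hence $B\otimes Z_0$ is a domain. It is graded by total degree in the variables, and $B\wot Z$ is the product of the graded pieces.
\end{proof}

Only finitely many modules of semi-invariants for a torus are Cohen--Macaulay in the situations studied by Stanley~\cite{Stanley}. The next lemma is a form of this fact.

\begin{lemma}
\label{le:window}
Let $P$ be a noetherian local ring, and let $u_{ij}$, for $1\le i,j\le m$, generate an $\fm_P$-primary ideal. Let $M=M_0\oplus\dots\oplus M_{2m}$ be a finitely generated $P$-module of depth greater than $m$. Suppose $M$ has commuting endomorphisms $X_1,\dots,X_m$ of degree $1$ and commuting endomorphisms $Y_1,\dots,Y_m$ of degree $-1$, with
\[
Y_jX_i=u_{ij}\ \text{ on $M_a$ for $a<2m$},\qquad X_iY_j=u_{ij}\ \text{ on $M_a$ for $a>0$}.
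\]
Then $M_m=0$.
\end{lemma}

\begin{proof}
The $X_i$ define a Koszul complex
\[
0\to M_0\to M_1\otimes P^m\to\dots\to M_m\otimes\textstyle\bigwedge^mP^m\to0 .
\]
The tensor product of $Y_j$ with contraction by the $i$th coordinate is a null-homotopy of $u_{ij}$. So the cohomology has finite length, and it agrees with the local cohomology of the complex. The latter vanishes in degrees $\le m$, by the hypothesis on depth. Thus the complex is exact, and $M_m=\sum X_iM_{m-1}$. The Koszul complex of the $Y_j$ running from $M_{2m-1}$ to $M_{m-1}$ likewise gives $M_{m-1}=\sum Y_jM_m$. Hence $M_m=\sum u_{ij}M_m$, and Nakayama's lemma applies.
\end{proof}

\section{The setup}
\label{se:setup}

Fix $n\ge2$ and a CM field $F$, with totally real subfield $F^+$, complex conjugation $c$, and Galois closure $F^{\rm gal}$ over $\QQ$. Set
\[
d=[F^+:\QQ],\qquad D=n^2d,\qquad m=nd/2 .
\]
We fix $\Qbar\cong\mathbb C$ and use the normalizations of \cite{Ten}. Thus the cyclotomic character $\eps$ has Hodge--Tate weight $-1$, and forms of weight zero on $\GL_n$ have Hodge--Tate weights $0,\dots,n-1$. Characters of Galois groups and of id\`ele class groups are identified. Let $k_0\subseteq k$ be a subfield and $\rhobar\colon G_F\to\GL_n(k_0)$ a continuous representation.

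\begin{hypothesis}
\label{hy:main}
The following conditions hold.
\begin{enumerate}[\quad\rm(1)]
\item $F$ contains an imaginary quadratic field $F_0$, and $d$ is even.
\item $p>n^2+1$, $p$ is unramified in $F$, and the places of $F^+$ above $p$ split in $F$.
\item $\rhobar$ is Fontaine--Laffaille above $p$, with weights $0,\dots,n-1$ at each embedding.
\item The image of $G_{F^{\rm gal}}$ under $\rhobar\times\rhobar^c$ contains $\SL_n(k_0)\times\SL_n(k_0)$.
\end{enumerate}
\end{hypothesis}

We assume this from now on. In particular $m$ is an integer, and $m\ge2$. An \emph{allowable} extension of $F$ is a CM field that is Galois and solvable over $F$ and unramified at $p$. As $\SL_n(k_0)$ is perfect, the hypothesis persists over allowable extensions.

\begin{chunk}
\label{ch:modular}
A \emph{level} is a compact open subgroup $K=\prod K_w$ of $\GL_n(\bbA_F^\infty)$ with $K_w=\GL_n(\mco_{F_w})$ for $w\mid p$. The orbifold
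\[
Y_K=\GL_n(F)\backslash\GL_n(\bbA_F)/K\,\mathrm U(n)^d\,\mathbb R_{>0}
\]
has dimension $D-1$. Since $[F(\zeta_p):F]>2n$, the isotropy groups of all the orbifolds in this paper have order prime to $p$. Let $\fm$ be the maximal ideal attached to $\rhobar$ in the abstract Hecke algebra away from a sufficiently large finite set of places. We say that $\rhobar$ is \emph{modular of level $K$} if
\[
\hh^{D/2}(Y_K,\mco)_{\fm}\ne0 .
\]
The rational cohomology at $\fm$ is cuspidal. Its Poincar\'e polynomial is a multiple of
\begin{equation}
\label{eq:BW}
t^{D/2-m}(1+t)^{2m-1};
\end{equation}
see \cite[Theorem 2.4.10]{Ten} and \cite[Lemme 3.14]{Clozel}. So the reduction of a cusp form of weight zero and level $K$ is modular of level $K$.

A \emph{level datum} $(S,K,\theta)$ consists of the following.
\begin{itemize}
\item A finite set $S$ of finite places of $F^+$, prime to $p$, such that $F/F^+$ and $\rhobar$ are unramified away from $S$ and $p$. We write $S_F$ for the places of $F$ above $S$.
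\item A level $K$ with $K_w=\GL_n(\mco_{F_w})$ for $w\notin S_F$.
\item A continuous character $\theta=\prod_{w\in S_F}\theta_w\colon K\to\mu_p(\mco)$.
\end{itemize}
For $v\in S$ we write $K_v$ and $\theta_v$ for the products over $w\mid v$.
\end{chunk}

\begin{chunk}
\label{ch:gamma}
Let $E$ be the Galois closure of an allowable extension. Then there is $\gamma\in G_E$ with $\ebar(\gamma)\ne1$ at which all the $\Gal(E/\QQ)$-conjugates of $\rhobar$ are scalar. Indeed, consider the image of $G_E$ in the product of the groups $\mathrm{PGL}_n(k_0)$. Its intersection with $\prod\mathrm{PSL}_n(k_0)$ is a subdirect product of nonabelian simple groups, and so is perfect. The abelianization of the image is therefore killed by $n$, whereas $\ebar|_{G_E}$ has order $p-1>n$.
\end{chunk}

Fix a set $\mci$ of $d/2$ embeddings $F^+\to\Qbar$. Given $\psi\colon G_F\to k^\times$, put
\[
\sbar=\rhobar\otimes\psi,\qquad \sbar'=\sbar^{c,\vee}\otimes\ebar^{1-2n},\qquad \rbar=\sbar\oplus\sbar'.
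\]

\begin{lemma}
\label{le:twist}
Given $S$ and $E$ as above and a prime $\ell>p$, there is a character $\psi$ with the following properties.
\begin{enumerate}[\quad\rm(1)]
\item Its Fontaine--Laffaille weight is $n$ at the embeddings above $\mci$, and $0$ at the others.
\item It is unramified above $S$, and $\psi(\varpi_v)$ has order $\ell$ for each $v\in S$, where $\varpi_v$ is a uniformizer of $F_v^+$.
\item The set $\Sigma$ of places $u\nmid p$ at which it ramifies is nonempty. Each $u\in\Sigma$ lies over a rational prime that splits completely in $E$, one has $u^c\notin\Sigma$, and $\psi|_{I_u}$ is tame of order divisible by $\ell$.
\item There is a prime $q\ne p$, split completely in $E$, such that at each $w\mid q$ the representation $\rbar$ is unramified and no ratio of Frobenius eigenvalues is $q$.
\end{enumerate}
\end{lemma}

\begin{proof}
We follow Chevalley's argument for congruence subgroups of units. Choose a character $\psi_0$ of $\prod F_w^\times$, the product over $w\in S_F$ and $w\mid p$, satisfying (1) and (2). Let $N$ be its order. Let $\mcu\subset F^\times$ be the group of units away from these places, and let $E'=E(\zeta_\ell,\mcu^{1/\ell})$. Choose $a$ with $\mcu\cap E'^{\times aN}\subseteq\mcu^N$. By the Grunwald--Wang theorem, an element of $\mcu\smallsetminus\mcu^N$ fails to be a $2aN$th power modulo a positive density of primes of $E'$.

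As $\mcu/\mcu^{2aN}$ is finite, there is a finite nonempty set $\Sigma$ of places of $F$, lying below degree one primes of $E'$, such that the kernel of $\mcu\to\prod_{u\in\Sigma}k(u)^\times$ lies in $\mcu^N$. We can take their residue characteristics to be distinct, unramified in $E$, and prime to $S$ and $p$. So there are characters $\psi_u$ of $k(u)^\times$ with $\psi_0\prod\psi_u$ trivial on $\mcu$. Since $\ell$ divides $|k(u)^\times|$ and $\mcu$ consists of $\ell$th powers modulo $u$, we can make the order of each $\psi_u$ divisible by $\ell$. Class field theory now gives $\psi$ satisfying (1)--(3).

Take $\gamma$ as in \ref{ch:gamma}, and multiply it by inertia elements of $E$ above the residue characteristic of one $u\in\Sigma$. This multiplies the values at $\gamma$ of the conjugates of $\psi$ by independent $\ell$th roots of unity, and does not affect $\ebar$ or the conjugates of $\rhobar$. So we can arrange that $\ebar(\gamma)$ is not a ratio of eigenvalues of $\gamma$ in any conjugate of $\rbar$. Chebotarev's theorem gives (4).
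\end{proof}

\begin{chunk}
\label{ch:standing}
Properties (1)--(4) persist over each allowable extension contained in $E$ whose degree over $F$ is less than $\ell$. Until the proof of Theorem~\ref{th:main} we fix a level datum and a character $\psi$ with these properties. We assume that $\ell$ is \emph{large}, meaning larger than a bound that depends on $\rhobar$ and the level datum but not on $\psi$. By (1), $\rbar$ is Fontaine--Laffaille with weights $0,\dots,2n-1$.
\end{chunk}

\section{Deformation rings and Taylor--Wiles primes}
\label{se:deformations}

\begin{chunk}
\label{ch:W}
Let $\mathcal G$ be the group $\mathcal G_{2n}$ of \cite[\S2.1]{CHT}. The symmetric pairing for which $\sbar$ and $\sbar'$ are isotropic extends $\rbar$ to a homomorphism $G_{F^+}\to\mathcal G(k)$ with multiplier $\ebar^{1-2n}$. It is centralized by $\nu(t)=\diag(t1_n,t^{-1}1_n)$. Accordingly
\[
\ad\rbar=W_-\oplus W_0\oplus W_+,\qquad W_+=\Hom(\sbar',\sbar)=W_-^*,\qquad W_0=\operatorname{Ind}_{G_F}^{G_{F^+}}\ad\sbar .
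\]
Let $\widetilde F$ be the field cut out by $\rbar$ and $\ebar$. A \emph{Taylor--Wiles prime of level $N$} is a place $v$ of $F^+$, away from $S$, $\Sigma$ and $p$ and split in $F$, such that $q_v\equiv1\bmod p^N$ and $\rbar(\Frob_v)$ has $2n$ distinct eigenvalues. The letter $Q$ denotes a finite set of such primes, each with an ordering of the eigenvalues. We record three facts.

(a) \emph{The four modules $W_\pm$ and $W_\pm^*(1)$ are absolutely irreducible and pairwise non-isomorphic, and $\hh^1(\Gal(\widetilde F/F^+),-)$ vanishes on them.} This follows from Hypothesis~\ref{hy:main}(4), since inertia at $\Sigma$ contains an element with image $\diag(\zeta_\ell1_n,1_n)$ that is trivial under $\ebar$.

(b) \emph{For $v\in S\cup Q$ one has $\hh^*(F_v^+,W_\pm)=0$.} By local duality and the Euler characteristic formula, it suffices that $W_\pm$ and $W_\pm(1)$ have no invariants. This is clear for $v\in Q$. For $v\in S$, a power $\Frob_v^a$, with $a$ independent of $\psi$, acts on them by $\psi(\varpi_v)^{\pm a}$. This is not $1$, as $\ell$ is large.

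(c) Let $\Sel(W_\pm)$ consist of the classes that are Fontaine--Laffaille at $p$ and unramified elsewhere, and let $b_\pm$ be its dimension. \emph{The dual Selmer group in $\hh^1(F^+,W_\pm^*(1))$ has dimension $b_\pm-m$.} Indeed, in the Greenberg--Wiles formula each real place contributes $-n(n-1)/2$. The weights of $\sbar$ exceed those of $\sbar'$ at half of the embeddings and are smaller at the rest, so the places above $p$ contribute $n^2d/2$. The sum is $m$.

We form the ring $Z$ of \ref{ch:Z} with these values of $m$ and $b_\pm$.
\end{chunk}

\begin{chunk}
\label{ch:rings}
Let $\Gamma$ be the Galois group over $F^+$ of the maximal pro-$p$ extension of $\widetilde F$. Let $\mathcal M\subset\SL_n(\mathbb F_p)$ be the group of monomial matrices. By Hypothesis~\ref{hy:main}(4), $\Gal(\widetilde F/F^+)$ contains $\Omega=(\mathcal M\times\mathcal M)\rtimes\langle c\rangle$, with $\ebar$ trivial on $\mathcal M\times\mathcal M$. The order of $\Omega$ is prime to $p$, so we may lift it to a subgroup of $\Gamma$. Fix a lift of $\rbar|_\Omega$ to $\mathcal G(\mco)$ that commutes with $\nu$ and has multiplier $\eps^{1-2n}$. A lift of $\rbar$ with multiplier $\eps^{1-2n}$ is \emph{normalized} if it restricts to this one. Every lift with this multiplier is conjugate to a normalized one.

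By \ref{ch:W}(b), the restriction of a lift to $v\in S\cup Q$ is conjugate to one that commutes with $\nu$. So for $w\mid v$ it has a canonical summand $\sigma_w$ lifting $\sbar|_{G_{F_w}}$, and these summands determine it. For each $w\in S_F$ choose a local deformation problem for $\sbar|_{G_{F_w}}$ whose lifting ring $R_w$ is equidimensional of dimension $1+n^2$, with generic points of characteristic zero. The unrestricted problem is one such \cite[Theorem 2.5]{Shotton}. Put $R^\loc=\widehat{\bigotimes}R_w$.

Let $R_Q$ be the universal ring for normalized lifts $r$ that satisfy these conditions: $r$ is Fontaine--Laffaille at $p$; each $\sigma_w$, for $w\in S_F$, belongs to the chosen problem; and
\begin{equation}
\label{eq:minimal}
r(I_v)\xrightarrow{\ \cong\ }\rbar(I_v)\quad\text{for $v\notin S\cup Q$ with $v\nmid p$.}
\end{equation}
Since $(\ad\rbar)^\Omega=(\ad\rbar)^\Gamma$, each cohomology class contains exactly one cocycle vanishing on $\Omega$. So the tangent space of $R_Q$ is a Selmer group.

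Conjugation by $\nu$ grades the rings $R_Q/\fm_{R_Q}^a$, with the entries of the upper right, diagonal and lower left blocks in degrees $1$, $0$ and $-1$. Let $A_i\subset R_Q$ be the part of degree $i$, and put $P_Q=A_0$. The $P_Q$-modules $A_1$ and $A_{-1}$ have minimal generators $x_1,\dots,x_{b_+}$ and $y_1,\dots,y_{b_-}$, dual to bases of $\Sel(W_\pm)$.
\end{chunk}

\begin{chunk}
\label{ch:traces}
The image of $\mco[\mathcal M\times\mathcal M]$ contains the matrix units of both diagonal blocks. So entries of the diagonal blocks, and products of an upper right entry with a lower left entry, are traces of elements of $\mco[G_F]$. Thus $P_Q$ is topologically generated by traces.

Its $\Qbar$-points are exactly the traces of the $\Qbar$-points of $R_Q$. Indeed, a point of $P_Q$ extends to the finitely generated algebra $\bigoplus A_i$, of which $P_Q$ is a summand. All the $x_iy_j$ then have positive valuation. After rescaling by $\nu$ the same is true of all the $x_i$ and $y_j$, and the point extends to $R_Q$.

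In the same way, suppose $r\colon G_{F^+}\to\mathcal G(\Qbar)$ has multiplier $\eps^{1-2n}$ and that the trace of $r|_{G_F}$ reduces to that of $\rbar$. Conjugating it to be standard on $\Omega$ and then rescaling turns it into a normalized lift of $\rbar$.
\end{chunk}

\begin{chunk}
\label{ch:framed}
Adding to the deformation problem a basis of each $\sigma_w$ up to scalars, for $w\in S_F$, adjoins $f=(n^2-1)|S_F|$ variables of degree zero. We obtain $R^\loc$-algebras $P_Q^\square\subseteq R_Q^\square$.

Let $h_Q$ be the dimension of the dual Selmer group in $\hh^1(F^+,W_0^*(1))$. Its classes are unrestricted at $S$ and trivial at $Q$. By Shapiro's lemma and the Greenberg--Wiles formula, the part of degree zero in the tangent space of $R_Q^\square$ over $R^\loc$ has dimension
\begin{equation}
\label{eq:g}
g_Q=h_Q+1+dn(n-1)-dn^2+2n|Q|-|S_F|=h_Q+1-2m+2n|Q|-|S_F| .
\end{equation}
The terms after $h_Q$ come from $\hh^0(F,\ad\sbar)$, from $p$, from infinity, from $Q$, and from the scalars in the framings.
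\end{chunk}

\begin{lemma}
\label{le:dimension}
One has $\dim P_\varnothing\ge1$.
\end{lemma}

\begin{proof}
Write $R^\square_\varnothing=R^\loc\pos{t_1,\dots,t_{g_\varnothing},x,y}/J$, with $J$ homogeneous. The local conditions outside $S$ are formally smooth. So the usual obstruction map embeds the dual of $J\otimes k$ in the dual of the dual Selmer group \cite[\S\S2.2--2.3]{CHT}, and it commutes with $\nu$. By \ref{ch:W}(c), $J$ is generated by $h_\varnothing$ elements of degree zero and $b_\pm-m$ elements of degree $\pm1$.

The latter are the entries of $B^+x$ and $B^-y$, for matrices $B^\pm$ with entries of degree zero. Taking parts of degree zero, we see that $P^\square_\varnothing$ is the quotient of $R^\loc\wot Z\pos{t_1,\dots,t_{g_\varnothing}}$ by $h_\varnothing$ elements and the $e$ entries of $T^\pm-B^\pm$. By Lemma~\ref{le:Z} and \eqref{eq:g}, its dimension is at least $1+f$.
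\end{proof}

Taylor--Wiles primes cannot remove the relations of degree $\pm1$, by \ref{ch:W}(b). They can, however, make the entries of $B^\pm$ part of a system of coordinates.

\begin{proposition}
\label{pr:TW}
There are integers $s,g\ge0$ such that the ring
\[
P_\infty=R^\loc\wot Z\pos{t_1,\dots,t_g}
\]
has dimension $1+f+2ns$ and has the following property. For each $N$ there are a set $Q$ of $s$ Taylor--Wiles primes of level $N$ and a surjection of $R^\loc$-algebras $P_\infty\twoheadrightarrow P_Q^\square$ taking $x_iy_j$ to $x_iy_j$. The sets $Q$ do not depend on the choice of the $R_w$.
\end{proposition}

\begin{proof}
Since $p>n^2+1$, some diagonal element of $\mathcal M\times\mathcal M$ has $2n$ distinct eigenvalues on $\rbar$. For example, take the powers of a primitive root with exponents $1,\dots,n-1,-n(n-1)/2$ on one block and their negatives on the other; for $n=2$ use $\pm1$ and $\pm2$. Let $\gamma_0\in G_F$ map to this element of $\Omega\subset\Gamma$.

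\emph{Step 1: triple symbols.} Choose cocycles $\phi_j^\pm$ and $\xi_i^\pm$, vanishing on $\Omega$, that represent bases of $\Sel(W_\pm)$ and of its dual Selmer group. The class of $\phi_j^\pm\cup\xi_i^\pm$ in $\hh^2(F^+,k(1))$ is locally trivial, and hence is zero. Choose continuous cochains $\eta_{ij}^\pm$ with $d\eta_{ij}^\pm=\phi_j^\pm\cup\xi_i^\pm$. Together they form a function $\eta\colon G_{F^+}\to k(1)^e$. For $\alpha,\beta\in G_{\widetilde F}$ one has
\[
\eta^\pm_{ij}(\gamma_0[\alpha,\beta])-\eta^\pm_{ij}(\gamma_0)
=\langle\phi^\pm_j(\beta),\xi^\pm_i(\alpha)\rangle-\langle\phi^\pm_j(\alpha),\xi^\pm_i(\beta)\rangle .
\]
By \ref{ch:W}(a), the values on $G_{\widetilde F}$ of the tuple of all the $\phi_j^\pm$ and $\xi_i^\pm$ span over $k$ the whole direct sum of their targets. The $e$ bilinear forms on the right are linearly independent on that sum. Hence the vectors $\eta(\gamma_0[\alpha,\beta])$ span $k(1)^e$.

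Let $S'$ be a finite set of places of $F^+$ containing $S$, those above $p$ and infinity, those below $\Sigma$, and those at which $\eta$ ramifies. An element $\gamma_0[\alpha,\beta]$ acts trivially on every abelian $p$-extension of $F^+(\zeta_p)$, and all the $\xi_i^\pm$ vanish on it. Chebotarev's theorem therefore gives Taylor--Wiles primes $v_1,\dots,v_e\notin S'$ of level $N$ such that:
\begin{itemize}
\item the $\xi_i^\pm$ vanish on the decomposition groups of the $v_a$;
\item the vectors $\eta(\Frob_{v_a})$ form a basis of $k(1)^e$;
\item every class in $\hh^1(G_{F^+,S'},\mu_p)$ is trivial at each $v_a$.
\end{itemize}
By the last property and Poitou--Tate duality, there is a character $\chi_a\colon G_{F^+}\to\mathbb F_p$ that ramifies exactly at $v_a$ and is trivial on the decomposition groups at $S'$.

\emph{Step 2: the usual primes.} The element $\gamma$ of \ref{ch:gamma} is central in $\Gal(\widetilde F(\zeta_{p^N})/F)$ and acts on $W_0^*(1)$ by a scalar other than $1$. So a nonzero class in $\hh^1(F^+,W_0^*(1))$ remains nonzero over $\widetilde F(\zeta_{p^N})$. Every simple $G_F$-submodule of $W_0^*(1)$ has a nonzero vector fixed by the semisimple element $\gamma_0$. Hence the class is nonzero at some Taylor--Wiles prime with Frobenius in $\gamma_0G_{\widetilde F(\zeta_{p^N})}$. We can thus enlarge $\{v_a\}$ to a set $Q$ with $s=e+h_\varnothing$ elements and $h_Q=0$.

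\emph{Step 3: the relations.} Let $\Lambda=k[\delta_1,\dots,\delta_e]/(\delta_1,\dots,\delta_e)^2$ and $\chi=\sum\delta_a\chi_a$. The lift $r_\Lambda=\nu(1+\chi/2)\rbar$ is normalized, and it is constant at $S'$. The $\chi_a$ are linearly independent. So $r_\Lambda$, with the constant framings, defines a surjection $P_Q^\square\to\Lambda$. Its kernel $\mathfrak a$ contains the $x_iy_j$ and the maximal ideal of $R^\loc$.

For the rest of the proof $A_1$ denotes the part of degree one in $R_Q^\square$. Put $\overline A=A_1/\mathfrak aA_1$. Over the quotient $\Lambda\oplus\overline A$ of $R_Q^\square$ the universal lift is
\[
\Big(1+\sum_j\phi_j^+x_j+\phi'\Big)r_\Lambda,
\]
where $\phi'$ is a cochain with values in $W_+\otimes\fm_\Lambda\overline A$ and $d\phi'=-\sum_j(\chi\cup\phi_j^+)x_j$. It follows that
\[
\phi'\cup\xi_i^+-\sum_j(\chi\cup\eta_{ij}^+)x_j
\]
is a $2$-cocycle with values in $\fm_\Lambda\overline A(1)$. Its local invariants sum to zero.

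At $v\in S'$ one has $\chi=0$, and $\phi'$ is a cocycle satisfying the local condition that defines $\Sel(W_+)$. So the invariant vanishes. At $v\notin S'\cup\{v_a\}$ all the cochains are unramified; for $v\in Q$ this uses \ref{ch:W}(b). So the invariant vanishes again. At $v_a$ the first term is zero. Therefore
\[
\sum_j\overline T{}^+_{ij}x_j=0\ \text{ in $\overline A$},\qquad\text{where }\ \overline T{}^\pm_{ij}=\sum_a\inv_{v_a}(\chi_a\cup\eta^\pm_{ij})\,\delta_a .
\]
At $v_a$ the cochain $\eta$ is an unramified homomorphism and $\chi_a$ is ramified. So $\inv_{v_a}(\chi_a\cup\eta)$ is a nonzero multiple of $\eta(\Frob_{v_a})$. Hence the $e$ elements $\overline T{}^\pm_{ij}$ form a basis of $\fm_\Lambda$.

Lift them to $T^\pm_{ij}\in P_Q^\square$. Then $\sum_jT^+_{ij}x_j$ lies in $\sum_j\mathfrak ax_j$. After changing the lifts by elements of $\mathfrak a$ we get $T^+x=0$. In the same way we get $T^-y=0$. This defines a map $Z\to P_Q^\square$. The $T^\pm_{ij}$ are linearly independent in the part of degree zero of the relative cotangent space of $R^\square_Q$. So $g=g_Q-e$ further elements give the surjection. The dimension of $P_\infty$ follows from Lemma~\ref{le:Z} and \eqref{eq:g}.
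\end{proof}

\section{Cusp forms and boundary cohomology}
\label{se:boundary}

\begin{chunk}
\label{ch:lifts}
Let $\Pi$ be a conjugate self-dual cuspidal representation of $\GL_{2n}(\bbA_F)$ of weight zero. It is tempered. It has a Galois representation $r_\Pi$, with Hodge--Tate weights $0,\dots,2n-1$, that is compatible with the local Langlands correspondence at all finite places and extends to $\mathcal G(\Qbar)$ with multiplier $\eps^{1-2n}$. See \cite[Theorem 2.1.1]{BLGGT} and \cite{Caraiani}.

We call $\Pi$ an \emph{automorphic lift} of $\rbar$ if it is unramified above $p$ and the semisimplified reduction of $r_\Pi$ is $\rbar$. By \ref{ch:traces} we may then regard $r_\Pi$ as a normalized lift. For $v\in S$, let $\pi(\sigma_v)$ be the representation of $\GL_n(F\otimes_{F^+}F_v^+)$ attached to $(\sigma_w)_{w\mid v}$. We say that $\Pi$ has \emph{type $(K,\theta)$} if $r_\Pi$ satisfies \eqref{eq:minimal} with $Q=\varnothing$, and $\pi(\sigma_v)|_{K_v}$ contains $\theta_v$ for each $v\in S$.
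\end{chunk}

\begin{lemma}
\label{le:monodromy}
For an automorphic lift $\Pi$, the Zariski closure of $r_\Pi(G_F)$ contains $\SL_{2n}$.
\end{lemma}

\begin{proof}
If $r_\Pi$ were reducible, it would have a crystalline constituent $\sigma$ lifting $\sbar$, with the same weights. The sum of the weights of $\det\sigma$ at $\tau$ and $\tau c$ would then depend on whether $\tau$ lies above $\mci$. This is impossible for an algebraic Hecke character. So $r_\Pi$ is irreducible.

By Lemma~\ref{le:twist}(3), its image contains an element $z$ of order $\ell$ lifting $\diag(\zeta_\ell1_n,1_n)$. Let $\mathfrak{gl}_{2n}=\fg_-\oplus\fg_0\oplus\fg_+$ be the decomposition under $z$. A $G_F$-stable subspace that meets $\fg_\pm$ nontrivially contains it, as one sees by reducing modulo $\varpi$ and using the irreducibility of $W_\pm|_{G_F}$. So a $G_F$-stable Lie subalgebra on which the trace form is nondegenerate either lies in $\fg_0$ or contains $\mathfrak{sl}_{2n}$.

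This applies to the Lie algebra $\mathfrak h$ of the Zariski closure, which is reductive, and to its commutant $\mathfrak c$. The Hodge--Tate weights are distinct, so $\mathfrak h$ is not scalar, and $\mathfrak c\subseteq\fg_0$. Suppose $\mathfrak h\subseteq\fg_0$. Then an eigenprojector $\pi$ of $z$ lies in $\mathfrak c$, and so do its $G_F$-conjugates. These are idempotents that commute with $\pi$ and are congruent to it, so they equal $\pi$. This contradicts irreducibility.
\end{proof}

\begin{chunk}
\label{ch:unitary}
Let $\mathsf G$ be the quasi-split group $\mathrm U(n,n)$ over $F^+$. Let $\mathsf P=\mathsf{MN}$ be its Siegel parabolic, with $\mathsf M$ identified with $\operatorname{Res}_{F/F^+}\GL_n$ as in \cite[\S2.2]{Ten}. We define a compact open subgroup $\widetilde K$ and a character $\widetilde\theta$ of it.
\begin{itemize}
\item For $v\in S$, let $\widetilde K_v=\overline N_vK_vN_v$, where $N_v$ and $\overline N_v$ are small $K_v$-stable lattices in $\mathsf N$ and its opposite. Let $\widetilde\theta_v$ be the inflation of $\theta_v$.
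\item Below $\Sigma$, take the Siegel parahoric and the Teichm\"uller lift of $\psi\circ\det$.
\item Elsewhere, take the standard hyperspecial subgroup and the trivial character.
\end{itemize}
For $v\in S$, let $z_v=\varpi_v^{\pm1}$ be the central element of $\mathsf M$ that contracts $N_v$. Let $U_v$ be its Hecke operator, normalized to induce $z_v$ on unnormalized Jacquet modules. On an admissible representation, inverting $U_v$ turns $\widetilde\theta_v$-eigenvectors into $\theta_v$-eigenvectors in the Jacquet module. This is Jacquet's lemma, and it holds over $k$ \cite[II.3]{Vigneras}. It also holds for derived invariants: apply it first to $\overline N_vK_v'N_v$, where $K'_v$ is open and normal in $K_v$ and has pro-order prime to $p$.

Let $\Sh$ be the locally symmetric space of $\mathsf G$ of level $\widetilde K$, which has complex dimension $D$. Let $\partial$ be its Borel--Serre boundary, and let $\mcl$ be the rank one $\mco$-local system that picks out $\widetilde\theta$-eigenvectors. Let $\tm$ be generated by the ideal of $\rbar$ in the spherical Hecke algebra at almost all split places, together with the elements $U_v-\omega(z_v)$ for $v\in S$. Here $\omega=\ebar^{n(n-1)/2}\det\sbar$ is the central character belonging to $\sbar$.

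We have $F^+\ne\QQ$, and $\rbar$ has length two and satisfies Lemma~\ref{le:twist}(4). So the theorem of Caraiani and Scholze~\cite[Theorem 1.1]{CS}, applied on a neat cover, gives
\begin{equation}
\label{eq:CS}
\hh^i(\Sh,\mcl/\varpi)_{\tm}=0\ \text{ for $i<D$},\qquad \hh^i_c(\Sh,\mcl/\varpi)_{\tm}=0\ \text{ for $i>D$}.
\end{equation}
Hence $H=\hh^D(\Sh,\mcl)_{\tm}$ is torsion-free and surjects onto $\hh^D(\partial,\mcl)_{\tm}$.
\end{chunk}

\begin{proposition}
\label{pr:boundary}
The groups $\hh^i(\partial,\mcl)_{\tm}$ are torsion, and this remains so if the level is shrunk away from $p$. Moreover, for all $i$,
\[
\dim_k\hh^i(\partial,\mcl/\varpi)_{\tm}=2\dim_k\hh^{i-D/2}(Y_K,k)_\fm .
\]
\end{proposition}

\begin{proof}
Only the stratum of $\mathsf P$ contributes. This is \cite[Theorem 2.4.2]{Ten}, whose proof uses only that $\rbar$ is a sum of two absolutely irreducible representations of dimension $n$. The cohomology of that stratum is obtained from the cohomology of the tower $\{Y_{K'}\}$ by inducing from $\mathsf P$ to $\mathsf G$ and taking derived $\widetilde\theta$-eigenvectors. Every eigensystem in the tower has a Galois representation \cite[Theorem 2.3.5]{Ten}. For those that contribute at $\tm$, it is $\sbar$ or $\sbar'$. We compute the contribution of $\sbar$ one place at a time.

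\emph{At $p$} there is one double coset. The stratum is a torus bundle, and the cohomology of the fibre is the sum of the coefficient systems $\bigotimes_\tau\bigwedge^{j_\tau}\fn_\tau^*$. Here $\tau$ runs over the embeddings of $F^+$, $\fn_\tau$ is the corresponding factor of $\operatorname{Lie}\mathsf N$, and $0\le j_\tau\le n^2$. A central unit $a$ acts on such a system by $\prod\tau(aa^c)^{j_\tau}$. These characters are distinct modulo $\varpi$, since $n^2<p-1$.

The central character of the eigensystem is $\omega$, which agrees with $\psi^n$ on the units at $p$. So only $\bigotimes_{\tau\in\mci}\det\fn_\tau^*$ contributes, in fibre degree $D/2$. By Dirichlet's unit theorem, $\mco_F^\times$ acts on this system by a character of infinite order. Hence its cohomology is torsion at every level, which proves the first assertion.

\emph{At $u\in\Sigma$} the double cosets are indexed by $0\le j\le n$, with $j=0$ the identity. On the $j$th one, the central units at $(u,u^c)$ act by $(\psi^{n-j},\psi^{-j})$. Comparing with $\omega$ and using $\ell>n$ gives $j=0$.

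Modulo $\varpi$, the conditions found at $p$ and $\Sigma$ are exactly those removed by untwisting by $\psi\circ\det$. We are left with $C\otimes(\psi\circ\det)$, shifted by $D/2$. Here $C$ is the cohomology at $\fm$, with coefficients in $k$, of the tower in which only the level above $S$ varies. It has admissible cohomology groups and does not depend on $\psi$.

\emph{At $v\in S$}, Jacquet's lemma replaces the induced representation by its Jacquet module. By the geometric lemma this is filtered by exact functors indexed by $0\le j\le n$, and the one with $j=0$ is the identity. On the $j$th piece, $z_v$ acts through $\diag(z_v1_{n-j},z_v^{-1}1_j)$ on a Jacquet module of $C\otimes(\psi\circ\det)$, up to a power of $q_v$. At our fixed level its eigenvalues are therefore $\psi(z_v)^{n-2j}$ times elements of a finite set independent of $\psi$. As $\ell$ is large, the eigenvalue $\omega(z_v)$ occurs only for $j=0$. Since $\theta$ is trivial modulo $\varpi$, the contribution of $\sbar$ is $\hh^{i-D/2}(Y_K,k)_\fm$.

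Now $\sbar'$ is the twist of $\rhobar^{c,\vee}\ebar^{1-n}$ by $(\psi^c)^{-1}\ebar^{-n}$. The same computation selects the complement of $\mci$ and the cosets $j=n$. The result is carried to the previous one by the automorphism $g\mapsto{}^t(g^c)^{-1}$ of $\mathsf M$.
\end{proof}

For a perfect complex $C$ over $\mco$, put
\[
\eu_a(C)=\sum_{i<a}(-1)^{a-1-i}\dim_k\hh^i(C\otimes^{\mathbf L}k).
\]
By universal coefficients, this is the number of generators of the torsion in $\hh^a(C)$, plus the same alternating sum formed with the rational Betti numbers.

\begin{corollary}
\label{co:boundary}
The following are equivalent: $\rhobar$ is modular of level $K$; the number $\eu_D(R\Gamma(\partial,\mcl)_{\tm})$ is nonzero; $\hh^D(\partial,\mcl)_{\tm}\ne0$.
\end{corollary}

\begin{proof}
The last two are equivalent because the cohomology is torsion. By Proposition~\ref{pr:boundary}, the number is twice $\eu_{D/2}(R\Gamma(Y_K,\mco)_\fm)$. If the rational Poincar\'e polynomial is $\mu$ times \eqref{eq:BW}, then the rational part of $\eu_{D/2}$ is $\mu\binom{2m-2}{m-1}$. So $\eu_{D/2}$ vanishes exactly when $\hh^{D/2}(Y_K,\mco)_\fm$ has no torsion and has rank zero.
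\end{proof}

\begin{lemma}
\label{le:dictionary}
The space $H\otimes\Qbar$ is a direct sum of eigenspaces $H[\Pi]$ for the spherical Hecke algebra. The $\Pi$ that occur are exactly the automorphic lifts of type $(K,\theta)$.
\end{lemma}

\begin{proof}
We use Mok's classification \cite[\S2.5]{Mok}, which is unconditional by \cite{AGIKMS,HD}. It attaches to each discrete automorphic representation of $\mathsf G$ a parameter $\boxplus\,\Pi_i[d_i]$, with each $\Pi_i$ conjugate self-dual and cuspidal. When the parameter is a single cuspidal $\Pi$, every member of its global packet is automorphic. A tempered local packet whose parameter factors through $\mathsf M$ consists of the summands of the corresponding induced representation.

The boundary cohomology is torsion, so $H\otimes\Qbar$ is interior cohomology and comes from the discrete spectrum. Since $\sbar'$ is not a twist of $\sbar$, each parameter that occurs is a single cuspidal $\Pi$. Conversely, an automorphic lift $\Pi$ is such a parameter, and its packet contains members that are discrete series at infinity. These contribute in degree $D$.

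It remains to compare local conditions. For $v\in S$, the members of the packet are summands of the representation induced from $\pi(\sigma_v)$, and their Jacquet modules have $\pi(\sigma_v)$ as a quotient. On the other pieces in the geometric lemma, an eigenvalue of $z_v$ reduces to $\psi(z_v)^{n-2j}$, with $j>0$, times a root of unity of order bounded in terms of $\rhobar$. So localization at $\tm$ leaves exactly the $\theta_v$-eigenvectors in $\pi(\sigma_v)$.

Below $\Sigma$, a generic representation contains $\widetilde\theta_v$ exactly when it is induced from an unramified representation of $\mathsf M$ twisted by $\psi\circ\det$. This is condition \eqref{eq:minimal}. At the remaining places both conditions say that $\Pi$ is unramified.
\end{proof}

\section{A criterion for modularity}
\label{se:criterion}

Call the level datum \emph{separating} if there is a rational prime $q_1$, split completely in $F$, with the following properties. Each $w\mid q_1$ lies in $S_F$, has $K_w=\GL_n(\mco_{F_w})$, and is unramified for $\rhobar$. Moreover $\theta_w$ is trivial for all $w\mid q_1$ except one place $w_1$, where it is $\theta_1\circ\det$ for a character $\theta_1$ of order $p$.

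\begin{theorem}
\label{th:criterion}
If $\rhobar$ is modular of level $K$, then $\rbar$ has an automorphic lift of type $(K,\theta)$. When the level datum is separating, the converse holds.
\end{theorem}

\begin{proof}
If $\rhobar$ is modular then $H\ne0$, by Corollary~\ref{co:boundary} and the surjection in \ref{ch:unitary}. Lemma~\ref{le:dictionary} gives the lift.

For the converse, suppose that the datum is separating, that $H\ne0$, and that $\rhobar$ is not modular of level $K$. At $w_1$, let $R_w$ classify the lifts on which inertia acts by the scalar $\theta_1$. At the other $w\mid q_1$ take the unramified lifts, and at the remaining $w\in S_F$ take all lifts.

\emph{Step 1: freeness over the diamond operators.} Let $Q$ be a set of Taylor--Wiles primes, and let $\Delta$ be the maximal $p$-quotient of $\prod_{v\in Q}(k(v)^\times)^{2n}$. Pass to the usual $\Delta$-cover of Iwahori level at $Q$, and localize at $\tm$ and at the ordered eigenvalues. We obtain a triangle $C_c\to C\to C_\partial$ of perfect complexes over $\mco[\Delta]$. Applying $-\otimes^{\mathbf L}_{\mco[\Delta]}\mco$ recovers the complexes for $Q=\varnothing$. This is a formal property of modules over the Iwahori--Hecke algebra; see \cite[\S5]{KT} and \cite[\S6.5]{Ten}.

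Represent $C_\partial$ by a minimal complex of free modules. It is exact after inverting $p$, by Proposition~\ref{pr:boundary}. So at every character of $\Delta$ the differential $C_\partial^{D-1}\to C_\partial^D$ has rank $\eu_D(R\Gamma(\partial,\mcl)_{\tm})$. This is zero by Corollary~\ref{co:boundary}. Thus $C_\partial=C_\partial^{<D}\oplus C_\partial^{\ge D}$, and $\hh^D(C_\partial^{\ge D})=0$.

Let $C'$ be the fibre of $C\to C_\partial^{\ge D}$. By \eqref{eq:CS}, $C'\otimes^{\mathbf L}k$ has no cohomology below degree $D$. By \eqref{eq:CS} and the triangle $C_c\to C'\to C_\partial^{<D}$, it has none above degree $D$. So $C'$ is a free module placed in degree $D$, and that module is $H_Q=\hh^D(C)$. The same argument applies after tensoring with $\mco$. Hence $H_Q$ is free over $\mco[\Delta]$, with coinvariants $H$.

As in Lemma~\ref{le:dictionary}, $H_Q\otimes\Qbar$ is a sum of eigenspaces $H_Q[\Pi]$, and each $r_\Pi$ gives a point of $R_Q$. By \ref{ch:traces}, $P_Q$ acts on $H_Q$ through Hecke operators. By local-global compatibility, $\mco[\Delta]$ acts through $P_Q$.

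\emph{Step 2: the Galois action.} Let $E=F^{\rm gal}$, and let $\tau_1,\dots,\tau_d$ be the $F_0$-embeddings of $F$ in $E$. For a representation $r$ of $G_F$, let $r_i$ be its conjugate by $\tau_i$, restricted to $G_E$. Let $r$ be the universal lift over $R_Q$. The $2d$ embeddings of $F$ pull a place of $E$ above $q_1$ back to $2d$ distinct places. So inertia above $q_1$ supplies elements $\gamma_1,\dots,\gamma_d\in G_E$ with
\begin{equation}
\label{eq:separate}
r_j(\gamma_i)=1\ \text{ for $j\ne i$},\qquad r_i(\gamma_i)=\diag(\zeta_p1_n,1_n),
\end{equation}
in a suitable homogeneous basis of $r_i$ lifting the standard one.

The space $\Sh$ is the Shimura variety for $h(z)=\diag(1_n,(z/\overline z)1_n)$ at each $\tau_i$. So $G_E$ acts on $H_Q$, commuting with $P_Q$. The product of $\Sh$ with the Shimura variety of $F_0^\times$ is of Hodge type. Hence the Eichler--Shimura relation holds on its intersection cohomology \cite{Wu}, and so on the interior cohomology of $\Sh$; see also \cite{Wedhorn}. The relation says that at almost all primes Frobenius is a root of the Hecke polynomial. Put
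\[
V=\kappa\otimes\bigotimes_{i=1}^d\textstyle\bigwedge^nr_i ,
\]
where $\kappa$ is the product of powers of $\eps$ and of the $\det r_i$ that makes the Hecke polynomial at split primes the characteristic polynomial of Frobenius on $V$. Its exact value will not matter. Let $V_\Pi$ be the specialization at $\Pi$. By Chebotarev's theorem:
\begin{equation}
\label{eq:ES}
\text{each $g\in G_E$ acts on $H_Q[\Pi]$ as a root of its characteristic polynomial on $V_\Pi$.}
\end{equation}

We claim that $H_Q[\Pi]$ is a direct sum of copies of $V_\Pi$. The argument is that of Nekov\'a\v r~\cite{Nekovar}, after Boston, Lenstra and Ribet. Let $\mathbf H$ be the Zariski closure of $G_E$ in $\GL(V_\Pi)\times\GL(H_Q[\Pi])$. Then \eqref{eq:ES} holds on $\mathbf H$. By Lemma~\ref{le:monodromy} and \eqref{eq:separate}, the image of $\mathbf H$ in $\GL(V_\Pi)$ is generated by the image of $\SL_{2n}^d$ and by some scalars. By \eqref{eq:ES}, the kernel $\mathbf U$ is unipotent.

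Choose a Levi factor of $\mathbf H$. By \eqref{eq:ES}, its scalars act on $H_Q[\Pi]$ as they do on $V_\Pi$, and the weights of $H_Q[\Pi]$ are weights of $V_\Pi$. As $V_\Pi$ is minuscule, the claim holds for the Levi factor. Suppose $\mathbf U\ne1$. The weights of $\operatorname{Lie}\mathbf U\subset\End(H_Q[\Pi])$ lie in the root lattice, so it has a nonzero vector $u$ of weight zero. For $t$ general in the maximal torus, $t\exp(u)$ is not semisimple, but by \eqref{eq:ES} it is a root of a separable polynomial. So $\mathbf U=1$, and the claim follows.

Consequently the action of $P_Q[G_E]$ on $H_Q$ factors through its image $\mathcal E$ in $\End_{R_Q}(V)$.

\emph{Step 3: raising and lowering operators.} Call the first $n$ basis vectors of each $r_i$ upper. The module $V$ has a basis of monomials. The entry of $V(g)$ from a monomial with $a$ upper factors to one with $a'$ upper factors lies in $A_{a'-a}$.

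For $0\le a\le 2m=nd$, write $a=(i-1)n+j$ with $1\le i\le d$ and $0\le j\le n$. Let $V_a$ be spanned by the monomials with $n$ upper factors from each of $r_1,\dots,r_{i-1}$, with $j$ from $r_i$, and with none from the rest. This is a joint eigenspace of the $\gamma_i$, since $p>n$. So its projector $\pr_a$ satisfies $p^d\pr_a\in\mathcal E$.

Modulo $\fm_{P_Q}$, the block $\pr_aV(g)\pr_a$ is a twist of $\bigwedge^j\sbar_i\otimes\bigwedge^{n-j}\sbar'_i$. This is absolutely irreducible by Hypothesis~\ref{hy:main}(4). So these blocks span the full matrix algebra over $P_Q$.

For $j<n$, the entries of the blocks $\pr_{a+1}V(g)\pr_a$ generate $A_1$. Otherwise some nonzero linear form on $A_1/\fm_{P_Q}A_1$ kills them. This form is a nonzero class in $\Sel(W_+)$, represented by a cocycle $\phi$. Since $W_+^{G_E}=0$, we have $\phi|_{G_E}\ne0$. Applying the form to the block gives an invertible matrix times the map
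\[
\textstyle\bigwedge^j\sbar_i\otimes\bigwedge^{n-j}\sbar_i'\longrightarrow\bigwedge^{j+1}\sbar_i\otimes\bigwedge^{n-j-1}\sbar_i'
\]
by which $\phi_i(g)$ acts as a derivation. Every entry of $\phi_i(g)$ occurs in this map up to sign, which is a contradiction. Likewise the entries of the blocks $\pr_aV(g)\pr_{a+1}$ generate $A_{-1}$.

Choose one monomial in each $V_a$, and let $\mathbf e_{a',a}$ be the corresponding matrix units. We have shown that $\mathcal E$ contains $p^{6d}$ times each of
\[
\mathbf e_{a,a},\qquad X_i=\sum_{a<2m}x_i\,\mathbf e_{a+1,a},\qquad Y_i=\sum_{a<2m}y_i\,\mathbf e_{a,a+1}\qquad(1\le i\le m).
\]
The exponent $6d$ does not depend on $Q$. These matrices satisfy the relations of Lemma~\ref{le:window}, with $u_{ij}=x_iy_j$ and with the grading given by the $\mathbf e_{a,a}$. By Step 2, the trace of $\mathbf e_{m,m}$ on the coinvariants of $H_Q[1/p]$ is $\rank H/\rank V$. This is nonzero and independent of $Q$.

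\emph{Step 4: patching.} Patch the modules $H_Q\otimes_{P_Q}P_Q^\square$ along the sets $Q$ of Proposition~\ref{pr:TW}, together with the finitely many integral endomorphisms just constructed. The result is a finitely generated $P_\infty$-module $M_\infty$. It is finite and free over a power series ring in $f+2ns$ variables over $\mco$, which acts through $P_\infty$. So $M_\infty$ is maximal Cohen--Macaulay. The operators $\mathbf e_{a,a}$, $X_i$ and $Y_i$ act on $M_\infty[1/p]$ with the same relations. Put $M_a=\mathbf e_{a,a}M_\infty[1/p]$. The computation of the trace shows that $M_m\ne0$.

An associated prime of $M_m$ is a minimal prime of $P_\infty$. By Lemma~\ref{le:Z} it is generated by a minimal prime $\mathfrak q$ of $R^\loc$, and $p\notin\mathfrak q$. Let $\fp$ be generated by $\mathfrak q$ and all the $x_iy_j$. Then
\[
P_\infty/\fp=(R^\loc/\mathfrak q)\pos{T^+,T^-,t_1,\dots,t_g}.
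\]
So $\fp$ is a prime in the support of $M_m$, it does not contain $p$, and it is minimal over the $x_iy_j$. Also $\dim P_\infty/\fp=\dim P_\infty-(2m-1)$. Hence $(M_\infty)_\fp$ has depth $2m-1$, which exceeds $m$.

The maximal minors of $T^\pm$ formed from the last $b_\pm-m$ columns are units at $\fp$. The equations $T^+x=0$ and $T^-y=0$ then show that, at $\fp$, the $x_iy_j$ with $i,j\le m$ generate the same ideal as all the $x_iy_j$. Lemma~\ref{le:window} now gives $(M_m)_\fp=0$, a contradiction.
\end{proof}

\section{Applications to level lowering and base change}
\label{se:applications}

It remains to move automorphic lifts of $\rbar$ between levels and fields. With Proposition~\ref{pr:TW} available, Taylor's argument~\cite{Taylor} applies to $\rbar$.

\begin{proposition}
\label{pr:lifting}
Suppose that every $v\in S$ splits in $F$, and that $q_w\equiv1\bmod p$ and $\rhobar|_{G_{F_w}}$ is trivial for all $w\in S_F$. For such $w$, let $K_w$ be the Iwahori subgroup, and let $R_w$ classify the lifts on which inertia has characteristic polynomial $(X-1)^n$. If $\rbar$ has an automorphic lift of type $(K,1)$, then $P_\varnothing$ is finite over $\mco$ and each of its $\Qbar$-points comes from an automorphic lift.
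\end{proposition}

\begin{proof}
The extension $F/F^+$ is unramified at all finite places, and $d$ is even. So $\mathsf G$ has an inner form that is compact at infinity and isomorphic to $\mathsf G$ at the finite places. Let $H(\theta)$ be its space of algebraic modular forms of weight zero, with level, character and localization as in \ref{ch:unitary}. Lemma~\ref{le:dictionary} holds for $H(\theta)$ by the same proof, using \cite[Corollaire 5.3, Th\'eor\`eme 5.4]{Labesse}. The isotropy groups have order prime to $p$. So the modules $H_Q(\theta)$ are free over $\mco[\Delta]$, and $H_Q(\theta)/\varpi$ does not depend on $\theta$.

Let $\theta'_w$ be given by $n$ distinct characters $\theta'_{w,i}$ of $k(w)^\times$ of order dividing $p$. Let $R'_w$ classify the lifts on which inertia has characteristic polynomial $\prod(X-\theta'_{w,i})$, and mark the resulting rings with a prime. Then $P_Q$ acts on $H_Q(1)$ and $P'_Q$ acts on $H_Q(\theta')$, and the two actions agree modulo $\varpi$.

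The surjections of Proposition~\ref{pr:TW} can be chosen to agree modulo $\varpi$ as well. Indeed, reduce the elements $x,y,T^\pm,t_i$ for the first problem and lift them homogeneously to the second. The entries of $T^+x$ and $T^-y$ then lie in $\varpi A'_{\pm1}$. We make them zero by changing $T^\pm$ by multiples of $\varpi$.

Simultaneous patching gives nonzero maximal Cohen--Macaulay modules $M_\infty$ over $P_\infty$ and $M_\infty'$ over $P_\infty'$ that agree modulo $\varpi$. The ring $R'^{\,\loc}$ has a unique minimal prime. The minimal primes of $R^\loc$ do not contain $p$, and each prime minimal over $\varpi$ contains exactly one of them. See \cite[Proposition 3.1]{Taylor} and \cite[\S6.2]{Ten}. By Lemma~\ref{le:Z} the same statements hold for $P'_\infty$ and $P_\infty$.

So $M'_\infty$ has full support. Then so does $M_\infty/\varpi$, and hence so does $M_\infty$. It follows that $H(1)$ has full support over $P_\varnothing$, which gives both assertions.
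\end{proof}

For an ideal $\mcn$ prime to $p$, let $K_1(\mcn)$ be the level consisting of the integral matrices whose last row is congruent to $(0,\dots,0,1)$ modulo $\mcn$.

\begin{theorem}
\label{th:main}
Let $F$ and $\rhobar\colon G_F\to\GL_n(k_0)$ satisfy Hypothesis~\ref{hy:main}. Let $F_1$ and $F_2$ be CM fields that are solvable Galois extensions of $F$, unramified at $p$. Let $\mcn$ be the prime-to-$p$ Artin conductor of $\rhobar|_{G_{F_2}}$. If $\rhobar|_{G_{F_1}}$ is modular of some level prime to $p$, then $\rhobar|_{G_{F_2}}$ is modular of level $K_1(\mcn)$.
\end{theorem}

The case $F_1=F_2=F$ is level lowering. The case $F_1=F$ is base change, and the case $F_2=F$ is descent.

\begin{proof}
Let $K$ be the given level over $F_1$. Choose a prime $q_1\equiv1\bmod p$ that splits completely in $F_2$ and above which $\rhobar$ is unramified. Choose a set $S$ for $F$, containing the places above $q_1$, so large that $K_w$ is the standard maximal compact subgroup away from $S$. Over each extension of $F$ we use the places above $S$.

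For $i=1,2$ and a place $w$ of $F_i$ above $S$, the characteristic zero lifts of $\rhobar|_{G_{F_{i,w}}}$ have finitely many inertial types. So by \cite[Lemma 4.1.2]{CHT} there is an allowable extension $L\supseteq F_1F_2$ over which all of them become unipotently ramified, and which satisfies the first sentence of Proposition~\ref{pr:lifting}.

We use three level data: $(K,1)$ over $F_1$; a separating datum $(K_1(\mcn),\theta)$ over $F_2$, with $\theta$ supported at one place $w_1\mid q_1$; and the Iwahori level over $L$. Choose $\ell>[L:F]$ large for all of them. Then choose $\psi$ over $F$ by Lemma~\ref{le:twist}, with $E$ the Galois closure of $L$. By \ref{ch:standing}, the preceding results apply over each of the three fields.

By Theorem~\ref{th:criterion}, $\rbar|_{G_{F_1}}$ has an automorphic lift of type $(K,1)$. Its base change to $L$ is cuspidal, by Lemma~\ref{le:monodromy}, and has Iwahori type by the choice of $L$. So Proposition~\ref{pr:lifting} applies over $L$. Write $P_L$ for the ring in that proposition.

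Over $F_2$, let $R_w$ classify the minimally ramified lifts of \cite[\S2.4.4]{CHT}, twisted by $\theta_1$ when $w=w_1$. These rings are formally smooth of dimension $1+n^2$, and a minimally ramified lift has the same Artin conductor as its reduction. Write $P_2$ for the resulting ring $P_\varnothing$. Restriction to $L$, followed by normalization, gives a map $P_L\to P_2$, since $P_L$ is generated by traces.

This map is finite, by the argument of Khare and Wintenberger. Indeed, work modulo a prime of $P_2$ containing $\fm_{P_L}$. A power of each $g\in G_{F_2}$ has characteristic polynomial in $k[X]$, so the trace of $g$ is algebraic over $k$. As traces generate $P_2$, the prime is maximal.

Thus $P_2$ is finite over $\mco$, and by Lemma~\ref{le:dimension} it has a $\Qbar$-point. By \ref{ch:traces} this comes from a lift $r$ satisfying the chosen local conditions. By Proposition~\ref{pr:lifting} and Lemma~\ref{le:monodromy}, $r|_{G_L}$ is automorphic and irreducible. Solvable descent in characteristic zero \cite[Lemma 2.2.2]{BLGGT} gives $r\cong r_\Pi$ for an automorphic lift $\Pi$ over $F_2$.

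For $w\ne w_1$ above $S$, the generic representation attached to $\sigma_w$ has conductor the $w$-part of $\mcn$. So it has a vector fixed by $K_1(\mcn)_w$, by \cite{JPSS}. At $w_1$ it contains $\theta_1\circ\det$. Hence $\Pi$ has type $(K_1(\mcn),\theta)$, and the converse in Theorem~\ref{th:criterion} completes the proof.
\end{proof}

\begin{chunk}
\label{ch:limits}
The proof allows $K_1(\mcn)$ to be replaced by any level that fixes a vector in the generic representations attached to the minimally ramified lifts. When $n=2$ and $\det\rhobar=\ebar^{-1}$ one may therefore take $K_0(\mcn)$. This is the $\GL_2$ form of the minimal level eigenclass from which \cite{IKM1,IKM2} start.

The parity of $d$ is used to balance the weights of $\sbar$ and $\sbar'$, so that both Selmer groups in \ref{ch:W}(c) exceed their duals by $m\ge2$. For any choice of regular weights the two excesses add up to $nd$. For $\GL_2$ over an imaginary quadratic field they can therefore at best both be $1$. The depth in Step 4 is then $1$, which is too small for Lemma~\ref{le:window}. That case needs a further idea.
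\end{chunk}

\begin{thebibliography}{99}

\bibitem{Ten} P.~Allen, F.~Calegari, A.~Caraiani, T.~Gee, D.~Helm, B.~Le Hung, J.~Newton, P.~Scholze, R.~Taylor and J.~Thorne, \emph{Potential automorphy over CM fields}, Ann. of Math. 197 (2023).

\bibitem{ANT} P.~Allen, J.~Newton and J.~Thorne, \emph{Automorphy lifting for residually reducible $l$-adic Galois representations, II}, Compos. Math. 156 (2020).

\bibitem{AGIKMS} H.~Atobe, W.~T.~Gan, A.~Ichino, T.~Kaletha, A.~M\'inguez and S.~W.~Shin, \emph{Local intertwining relations and co-tempered $A$-packets of classical groups}, arXiv:2410.13504.

\bibitem{BLGGT} T.~Barnet-Lamb, T.~Gee, D.~Geraghty and R.~Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. 179 (2014).

\bibitem{BC} J.~Bella\"iche and G.~Chenevier, \emph{Families of Galois representations and Selmer groups}, Ast\'erisque 324 (2009).

\bibitem{CG} F.~Calegari and D.~Geraghty, \emph{Modularity lifting beyond the Taylor--Wiles method}, Invent. Math. 211 (2018).

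\bibitem{CV} F.~Calegari and A.~Venkatesh, \emph{A torsion Jacquet--Langlands correspondence}, Ast\'erisque 409 (2019).

\bibitem{Caraiani} A.~Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. 161 (2012); \emph{Monodromy and local-global compatibility for $l=p$}, Algebra Number Theory 8 (2014).

\bibitem{CS} A.~Caraiani and P.~Scholze, \emph{On the generic part of the cohomology of non-compact unitary Shimura varieties}, Ann. of Math. 199 (2024).

\bibitem{Clozel} L.~Clozel, \emph{Motifs et formes automorphes: applications du principe de fonctorialit\'e}, in Automorphic forms, Shimura varieties, and $L$-functions I, Academic Press, 1990.

\bibitem{CHT} L.~Clozel, M.~Harris and R.~Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES 108 (2008).

\bibitem{DT} A.~Dotto and J.~Thorne, \emph{On the modularity of residually reducible Galois representations of rank 2}, arXiv:2610.41764.

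\bibitem{Gee} T.~Gee, \emph{Automorphic lifts of prescribed types}, Math. Ann. 350 (2011).

\bibitem{HD} C.~Halleck-Dub\'e, \emph{The weighted fundamental lemma for non-split groups}, arXiv:2611.26750.

\bibitem{HLTT} M.~Harris, K.-W.~Lan, R.~Taylor and J.~Thorne, \emph{On the rigid cohomology of certain Shimura varieties}, Res. Math. Sci. 3 (2016).

\bibitem{IKM1} S.~Iyengar, C.~Khare and J.~Manning, \emph{Congruence modules and the Wiles--Lenstra--Diamond numerical criterion in higher codimensions}, arXiv:2206.08212.

\bibitem{IKM2} S.~Iyengar, C.~Khare and J.~Manning, \emph{Freeness of Hecke modules at non-minimal levels}, arXiv:2208.13097.

\bibitem{JPSS} H.~Jacquet, I.~Piatetski-Shapiro and J.~Shalika, \emph{Conducteur des repr\'esentations du groupe lin\'eaire}, Math. Ann. 256 (1981).

\bibitem{KT} C.~Khare and J.~Thorne, \emph{Potential automorphy and the Leopoldt conjecture}, Amer. J. Math. 139 (2017).

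\bibitem{KW} C.~Khare and J.-P.~Wintenberger, \emph{On Serre's conjecture for 2-dimensional mod $p$ representations of $\Gal(\overline{\QQ}/\QQ)$}, Ann. of Math. 169 (2009).

\bibitem{Labesse} J.-P.~Labesse, \emph{Changement de base CM et s\'eries discr\`etes}, in On the stabilization of the trace formula, International Press, 2011.

\bibitem{Labute} J.~Labute, \emph{Mild pro-$p$-groups and Galois groups of $p$-extensions of $\QQ$}, J. Reine Angew. Math. 596 (2006).

\bibitem{Mok} C.~P.~Mok, \emph{Endoscopic classification of representations of quasi-split unitary groups}, Mem. Amer. Math. Soc. 235 (2015).

\bibitem{Nekovar} J.~Nekov\'a\v r, \emph{Eichler--Shimura relations and semisimplicity of \'etale cohomology of quaternionic Shimura varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).

\bibitem{Ribet} K.~Ribet, \emph{On modular representations of $\Gal(\overline{\QQ}/\QQ)$ arising from modular forms}, Invent. Math. 100 (1990).

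\bibitem{Scholze} P.~Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015).

\bibitem{Shotton} J.~Shotton, \emph{The Breuil--M\'ezard conjecture when $l\ne p$}, Duke Math. J. 167 (2018).

\bibitem{SW} C.~Skinner and A.~Wiles, \emph{Residually reducible representations and modular forms}, Publ. Math. IH\'ES 89 (1999).

\bibitem{Stanley} R.~Stanley, \emph{Linear Diophantine equations and local cohomology}, Invent. Math. 68 (1982).

\bibitem{Taylor} R.~Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations, II}, Publ. Math. IH\'ES 108 (2008).

\bibitem{TV} D.~Treumann and A.~Venkatesh, \emph{Functoriality, Smith theory, and the Brauer homomorphism}, Ann. of Math. 183 (2016).

\bibitem{Vigneras} M.-F.~Vign\'eras, \emph{Repr\'esentations $l$-modulaires d'un groupe r\'eductif $p$-adique avec $l\ne p$}, Birkh\"auser, 1996.

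\bibitem{WE} C.~Wang-Erickson, \emph{Presentations of non-commutative deformation rings via $A_\infty$-algebras and applications to deformations of Galois representations and pseudorepresentations}, preprint.

\bibitem{Wedhorn} T.~Wedhorn, \emph{Congruence relations on some Shimura varieties}, J. Reine Angew. Math. 524 (2000).

\bibitem{Wu} Z.~Wu, \emph{Eichler--Shimura relation on intersection cohomology}, arXiv:2203.09355.

\end{thebibliography}

\end{document}
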